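\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\renewcommand{\mod}{\operatorname{mod}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\wB}{\widehat{B}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Selfinjective algebras of finite type]{Selfinjective algebras of finite representation type over an arbitrary field}
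\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nonsimple selfinjective algebras of finite representation type over any field are exactly the filtered deformations of the orbit algebras of Dynkin type, and we describe them up to socle equivalence. All of them are socle equivalent to orbit algebras if and only if the field is perfect. As an application, we determine for every $r$ those without cycles of indecomposable modules of length at most $r$.
\end{abstract}
\maketitle

\section*{Introduction and the main results.}

We fix a field $K$. Algebras are finite dimensional over $K$ and, apart from auxiliary quotients and endomorphism algebras, basic and indecomposable. We write $\mod A$ for the category of finite dimensional right $A$-modules, $\Gamma_A$ for its Auslander--Reiten quiver, $\Gamma_A^s$ for the stable part, $\tau$ for the translation, and $D=\Hom_K(-,K)$. For $A$ selfinjective we put $\ol A=A/\soc A$. Two such algebras $A,A'$ are \emph{socle equivalent} if $\ol A\cong\ol{A'}$. An \emph{orbit algebra of Dynkin type} is an algebra $\wB/G$, where $\wB$ is the repetitive category of a tilted algebra $B$ of Dynkin type and $G$ is an admissible group of automorphisms.

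Over an algebraically closed field, Riedtmann's classification says that every nonsimple selfinjective algebra of finite representation type is socle equivalent to an orbit algebra of Dynkin type (\cite{BLR}, \cite{Rd1}, \cite{Rd2}, \cite{Rd3}; see also \cite{S}, \cite{Bo}). Skowro\'nski and Yamagata asked whether this remains true over any field \cite[Section 12]{SY1}. For partial results see \cite{BS1}, \cite{BS2}, \cite{YX} and the survey \cite{SY3}; Nakayama algebras over perfect fields were studied in \cite{Ku}. Jaworska-Pastuszak and Skowro\'nski \cite{JPS} proved that the algebras without short cycles of modules are the orbit algebras $\wB/(\varphi\nu^2)$, where $\nu$ is the Nakayama automorphism and $\varphi$ is strictly positive. The most general earlier result known to us is \cite{SY2}, where the algebras socle equivalent to $\wB/(\varphi\nu)$, with $\varphi$ positive, are characterized by hereditary stable slices. We answer the question with no assumption on cycles or slices.

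Three notions are needed. First, let $A$ be nonsimple, selfinjective and of finite representation type. By \cite{Rd1} and \cite{T}, $\Gamma_A^s=\Z\Delta/\Pi$ for a valued Dynkin quiver $\Delta$, the \emph{type} of $A$, and an infinite cyclic group $\Pi$. The quiver $\Z\Delta$ has a \emph{height function}, which grows by $1$ along arrows and by $2$ under $\tau^{-1}$. Let a generator of $\Pi$ raise heights by $w>0$, and let $h$ be the Coxeter number of $\Delta$. As in \cite{As}, we call $f=w/(2h-2)$ the \emph{frequency} of $A$.

Second, heights define a grading on every orbit algebra of Dynkin type (see Section 1). A \emph{filtered deformation} of a graded algebra $R$ is an algebra $A$ with a finite chain of ideals $A=A_{\ge0}\supseteq A_{\ge1}\supseteq\dots\supseteq0$ such that $A_{\ge i}A_{\ge j}\subseteq A_{\ge i+j}$, together with a graded isomorphism from $\gr A=\bigoplus A_{\ge j}/A_{>j}$ to $R$.

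Third, an algebra with radical $J$ is \emph{split} if it equals $S\oplus V\oplus J^2$, where $S$ is a subalgebra complementing $J$ and $V\subseteq J$ is an $S$-subbimodule. This is the usual condition for being given by a species with relations (compare \cite{Be}).

\begin{thmA}
Let $A$ be a nonsimple algebra over a field $K$. The following statements are equivalent.
\begin{enumerate}[\rm(i)]
\item $A$ is selfinjective of finite representation type.
\item $A$ is a filtered deformation of an orbit algebra $R$ of Dynkin type.
\end{enumerate}
In this case $R$ is determined by $A$ up to isomorphism, and $\Gamma_A\cong\Gamma_R$.
\end{thmA}

The next theorem describes the deformations. It involves Riedtmann's algebras $D(T,1)$, recalled in Section 3, and algebras $R[N]$, defined in Section 4. The latter arise from $R$ by replacing a corner $eRe$ with a selfinjective Nakayama algebra $N$, called a core.

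\begin{thmB}
Let $A$ and $R$ be as in Theorem A, and let $f$ be the frequency of $A$.
\begin{enumerate}[\rm(1)]
\item If $f>1$, then $A\cong R$. If $f=1$, then $A$ is socle equivalent to $R$.
\item If $f<1$, then $A$ has type $\mathbb A_n$ or $\mathbb D_{3k}$ and is socle equivalent to $R[N]$ for a core $N$ of $R$. Conversely, every algebra $R[N]$ is selfinjective of finite representation type.
\item $A$ is socle equivalent to an orbit algebra of Dynkin type if and only if $\ol A$ is split.
\item If $A$ is split, then either $A\cong R$, or $K$ has characteristic $2$ and $A\cong F\otimes_K D(T,1)$ for a division algebra $F$ and a Brauer tree $T$.
\end{enumerate}
\end{thmB}

\begin{thmC}
For a field $K$ the following statements are equivalent.
\begin{enumerate}[\rm(i)]
\item Every nonsimple selfinjective $K$-algebra of finite representation type is socle equivalent to an orbit algebra of Dynkin type.
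\item $K$ is perfect.
\end{enumerate}
If $K$ is imperfect, then {\rm(i)} fails for every type and every frequency $f<1$ which occur together for an orbit algebra.
\end{thmC}

Over a perfect field every algebra is split, so Theorem B(4) gives the algebras up to isomorphism. Over an imperfect field Theorem B(2) reduces the problem to Nakayama algebras, which we do not classify further.

A \emph{cycle of length} $r\ge 1$ is a sequence $X_0\to X_1\to\dots\to X_r=X_0$ of nonzero nonisomorphisms between indecomposable modules.

\begin{corD}
Let $A$ be a nonsimple selfinjective algebra of finite representation type, and let $r\ge1$. The following statements are equivalent.
\begin{enumerate}[\rm(i)]
\item $\mod A$ has no cycle of length at most $r$.
\item $\mod A$ has no cycle of projective modules of length at most $r$.
\item $A\cong\wB/(\varphi\nu^r)$ for a tilted algebra $B$ of Dynkin type and a strictly positive automorphism $\varphi$ of $\wB$.
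\item The frequency of $A$ is greater than $r$.
\end{enumerate}
\end{corD}

For $r=2$, condition (i) forces finite representation type \cite{HL}, and the equivalence of (i) and (iii) is the main theorem of \cite{JPS}.

Section 1 introduces the height grading. Section 2 treats filtered deformations in general, and the frequencies $f\ge1$. Section 3 transfers Riedtmann's description of the fractional frequencies to arbitrary fields. Section 4 treats the deformations with $f<1$, and Section 5 contains the counterexamples. The proofs are completed in Section 6. For background we refer to \cite{ASS} and \cite{SY4}.

\section{Orbit algebras of repetitive categories.}

We regard algebras as locally bounded categories $\Lambda$, with morphism spaces $\Lambda(x,y)$ and indecomposable projective modules $P_x=\Lambda(-,x)$. The \emph{repetitive category} $\wB$ has objects $(i,x)$, with $i\in\Z$ and $x\in B$. The space of morphisms $(i,x)\to(j,y)$ is $B(x,y)$ if $j=i$, is $DB(y,x)$ if $j=i+1$, and is zero otherwise. We put $\nu(i,x)=(i+1,x)$. An automorphism is \emph{positive} if it never decreases the first coordinate, and \emph{strictly positive} if moreover it increases it for some object. A group of automorphisms is \emph{admissible} if it acts freely on the objects with finitely many orbits.

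By a \emph{Dynkin category} we mean a connected, selfinjective, locally representation-finite category $\Lambda$ with $\Gamma^s_\Lambda=\Z\Delta$ for a valued Dynkin quiver $\Delta$. We use the following known facts.
\begin{itemize}
\item If $B$ is tilted of Dynkin type, then $\wB$ is a Dynkin category \cite{Ho}, \cite{HW}.
\item If $B$ has finite global dimension, then $\underline{\mod}\,\wB\simeq D^b(\mod B)$ \cite{Ha}.
\item For a Dynkin category $\Lambda$ and an admissible group $G$, the push-down functor $\mod\Lambda\to\mod\Lambda/G$ is dense and $\Gamma_{\Lambda/G}=\Gamma_\Lambda/G$ \cite{G}.
\end{itemize}

Let $\Lambda$ be a Dynkin category. We extend the height function $d$ of $\Z\Delta$ to $\Gamma_\Lambda$ by $d(P_x)=d(\rad P_x)+1$, and write $d(x)=d(P_x)$. Only finitely many vertices have a given height. Every nonisomorphism between indecomposable modules is a sum of compositions of irreducible maps, so a nonzero one raises the height. In particular, indecomposable modules have division algebras as endomorphism algebras. Each automorphism $\varphi$ of $\Lambda$ raises all heights by a constant $|\varphi|\in\Z$.

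The Nakayama functor gives an automorphism $\nu$ of $\Lambda$ with natural isomorphisms $\Lambda(y,\nu x)\cong D\Lambda(x,y)$. Thus $P_{\nu x}$ is the injective envelope of the top of $P_x$. We put $L=|\nu|>0$. The proof of (ii) below is a variant of the slice arguments of \cite{BLR}, \cite{HW} and \cite{SY2}.

\begin{prop}\label{heights}
Let $\Lambda$ be a Dynkin category of type $\Delta$, and let $X,Y$ be indecomposable modules.
\begin{enumerate}[\rm(i)]
\item If $\Hom(X,Y)\ne0$, then $0\le d(Y)-d(X)\le L$. If $\Ext^i(X,Y)\neq0$ for some $i\ge1$, then $d(Y)<d(X)$.
\item The full subcategory $B$ on the objects $x$ with $-L<d(x)\le0$ is a tilted algebra of type $\Delta$, and $\Lambda\cong\wB$.
\item $\nu$ acts on $\Z\Delta$ as $\tau^{1-h}$, and so $L=2h-2$.
\item Every automorphism $\sigma$ with $|\sigma|=0$ fixes an object.
\end{enumerate}
\end{prop}

\begin{proof}
(i) If $x$ lies in the support of the image of a map $X\to Y$, then there are nonzero maps $P_x\to X$ and $Y\to P_{\nu x}$. This gives the first claim. For the second, a nonsplit extension and the projective covers give a chain of nonzero nonisomorphisms from $Y$ through $\Omega^{i-1}X$ to $X$.

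(ii) The objects of $B$ represent the $\nu$-orbits. For $x,y\in B$, part (i) shows that $\Lambda(x,\nu^ky)=0$ unless $k\in\{0,1\}$, and $\Lambda(x,\nu y)\cong DB(y,x)$. Hence $(i,x)\mapsto\nu^ix$ defines an isomorphism $\wB\cong\Lambda$. The algebra $B$ is directed, so it has finite global dimension.

The nonprojective vertices of heights $0$ and $1$ form a section $\Sigma$ of $\Z\Delta$. Let $M$ be their direct sum. Then $H=\End(M)$ is a triangular $2\times2$ matrix algebra with semisimple diagonal entries, and is hereditary of type $\Delta$. If $M(x)\ne0$, there are nonzero maps $P_x\to M$ and $M\to P_{\nu x}$. So $d(x)\le0<d(x)+L$, and $M$ is a $B$-module.

No arrow of $\Gamma_\Lambda$ joins two projectives. Hence every path from height $\le0$ to height $\ge1$ meets $\Sigma$. A nonzero map $P_x\to P_y$ with $x,y\in B$ has nonzero composition with some map $P_y\to P_{\nu x}$, and the latter factors through $\add M$. Therefore $M$ is faithful over $B$.

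By (i), $\Hom(M,\tau_\Lambda M)=0$, and $\tau_BM$ embeds in $\tau_\Lambda M$. A faithful module with $\Hom_B(M,\tau_BM)=0$ has projective dimension at most one and no self-extensions (see \cite[VIII.5.1, VIII.5.2]{ASS}). The almost split sequences show that $\Sigma$ generates $K_0(\underline{\mod}\,\Lambda)\cong K_0(B)$. So $M$ has at least as many summands as $B$, and is a tilting module. Thus $B$ is tilted of type $\Delta$.

(iii) We have $\underline{\mod}\,\Lambda\simeq D^b(\mod H)$, where the double shift acts on objects as $\tau^{-h}$. Now use $\tau=\Omega^2\nu$.

(iv) The automorphism $\sigma$ permutes two bases of $K_0(B)$, namely the simple modules and $\Sigma$. Comparing traces, it has equally many fixed points on both. It acts on the finite tree $\Sigma$ and reverses no edge, because it preserves heights. So it fixes a vertex of $\Sigma$.
\end{proof}

By (iv), an admissible group $G$ embeds in $\Z$ via $\varphi\mapsto|\varphi|$. So $G=(g)$ with $w=|g|>0$, and $R=\Lambda/G$ has frequency $w/L$. We grade $R$ by placing $\Lambda(x,y)$ in degree $d(y)-d(x)$. Then $R_0$ is a product of division algebras, and the duality defining $\nu$ shows that $\soc R=R_L$. Moreover,
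\begin{equation}\label{cong}
\text{the degrees occurring in $R(x,y)$ lie in $[0,L]$ and are congruent modulo $w$.}
\end{equation}

\begin{lem}\label{split}
If $R$ is an orbit algebra of Dynkin type, then $R$ and $\ol R$ are split.
\end{lem}

\begin{proof}
Let $x\ne y$ and $\Lambda(x,y)\ne0$. The full subcategory on $x,y$ is the hereditary algebra of the bimodule $\Lambda(x,y)$, and has finite representation type. By \cite{DR}, one of the two dimensions of this bimodule equals $1$, so the bimodule is simple. Take $S=R_0$, and let $V$ be the sum of those radical components $\Lambda(x,y)$ which do not lie in the square of the radical. The same choice works for $\ol R$.
\end{proof}

\section{Filtered deformations of orbit algebras.}

We use two standard facts. First, for modules with finite filtrations over a filtered algebra, lifting a free resolution gives
\begin{equation}\label{ext}
\dim\Ext^i_A(X,Y)\le\dim\Ext^i_{\gr A}(\gr X,\gr Y).
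\end{equation}
Second, we have the following observation of Auslander.

\begin{lem}\label{aus}
Let $A$ be selfinjective, and let $M$ be a module having $A$ as a direct summand. If $\End_A(M)$ has global dimension at most $2$, then $\add M=\mod A$.
\end{lem}

\begin{proof}
For any module $X$, an injective copresentation shows that $\Hom_A(M,X)$ is a second syzygy, hence projective. As $M$ is a generator, $X\in\add M$.
\end{proof}

Let $A$ be of finite representation type. Let $\cG$ be the graded category with the same objects as $\mod A$ and with $\cG_j(X,Y)=\rad^j(X,Y)/\rad^{j+1}(X,Y)$, where $\rad$ is the radical of $\mod A$. The radical layers theorem of Igusa and Todorov (\cite{IT}, see also \cite[4.2]{Iy}) states that an almost split sequence $0\to\tau Z\to Y\to Z\to0$ induces exact sequences
\begin{gather*}
0\to\cG(-,\tau Z)\to\cG(-,Y)\to\rad\cG(-,Z)\to0,\\
0\to\cG(Z,-)\to\cG(Y,-)\to\rad\cG(\tau Z,-)\to0,
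\end{gather*}
with maps of degree one. Also $\cG(-,\rad P)\cong\rad\cG(-,P)$ for $P$ indecomposable projective.

We put $A^{\gr}=\cG(A,A)$. Over an algebraically closed field this is the standard form of $A$ considered in \cite{BG}. The first half of the next proof is also essentially contained in \cite{IT}.

\begin{prop}\label{direct}
Let $A$ be nonsimple, selfinjective and of finite representation type. Then $R=A^{\gr}$ is an orbit algebra of Dynkin type with its height grading, $\cG\simeq\mod R$, and $\Gamma_R\cong\Gamma_A$.
\end{prop}

\begin{proof}
The contravariant sequences show that $\cG$ has global dimension at most $2$. The covariant ones show that $\Ext^i(S_Z,\cG(-,X))=0$ for $i=0,1$, where $S_Z$ is the simple functor at a nonprojective $Z$. Hence restriction to the projective objects gives a fully faithful functor $\cG\to\mod R$, $X\mapsto X^{\gr}=\cG(A,X)$. In particular, $\dim\Hom_R(X^{\gr},Y^{\gr})=\dim\Hom_A(X,Y)$.

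Let $P$ be indecomposable projective with top $U$. Then $P^{\gr}$ has radical $(\rad P)^{\gr}$ and top $U^{\gr}$. Therefore
\[
\dim\Ext^1_R(U^{\gr},R)=\dim\Hom_A(\rad P,A)-\dim\Hom_A(P,A)+\dim\Hom_A(U,A)=0.
\]
So $R$ is selfinjective, and $\cG\simeq\mod R$ by Lemma \ref{aus}. The irreducible maps and the sequences above give $\Gamma_R\cong\Gamma_A$.

All indecomposable $R$-modules are now graded. By \cite{GG}, the indecomposable graded $R$-modules are their shifts $(X,i)$, $i\in\Z$. Here $\Hom((X,i),(Y,j))=\cG_{j-i}(X,Y)$, arrows raise $i$ by one, and $\tau(X,i)=(\tau X,i-2)$. Let $\Lambda$ be a connected component of the category of the projective modules $(P,i)$. It is selfinjective and locally representation-finite.

Write $\Gamma_A^s=\Z\Delta/\Pi$. A height-preserving automorphism of $\Z\Delta$ has finite order, so no nontrivial element of $\Pi$ preserves heights. Hence $v\mapsto(\Pi v,d(v))$ is injective and, for a suitable normalization of $d$, identifies $\Z\Delta$ with $\Gamma_\Lambda^s$. Thus $\Lambda$ is a Dynkin category with heights $d(X,i)=i$. The shifts preserving $\Lambda$ form a group $G\cong\Pi$, and $R=\Lambda/G$ as a graded algebra. Apply Proposition \ref{heights}(ii).
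\end{proof}

\begin{prop}\label{converse}
Let $A$ be a filtered deformation of an orbit algebra $R=\Lambda/G$ of Dynkin type. Then $A$ is selfinjective of finite representation type, and $A^{\gr}\cong R$.
\end{prop}

\begin{proof}
By \eqref{ext}, $A$ is selfinjective. Grade the push-down of an indecomposable $\Lambda$-module $X$ by placing $X(x)$ in degree $d(X)-d(x)$. Taking one $X$ from each $G$-orbit, we obtain a graded module $M=R\oplus M'$ with $\add M=\mod R$. The space $\Ext^i_R(M,M)$ is a sum of spaces $\Ext^i_\Lambda(X,Y)$, placed in degrees $d(Y)-d(X)$. By Proposition \ref{heights}(i),
\begin{equation}\label{van}
\End_R(M)_j=0\ \text{ for } j<0,\qquad \Ext^i_R(M,M)_j=0\ \text{ for } i\ge1,\ j\ge0.
\end{equation}

We lift $M$ by the usual obstruction argument. Choose a resolution $(P_\bullet,\partial)$ of $M'$ by finitely generated graded free modules. Choose filtered free $A$-modules $\widetilde P_n$ with $\gr\widetilde P_n=P_n$. The complex $\cE_j$ with terms $\cE^i_j=\prod_n\Hom_R(P_n,P_{n-i})_j$ has cohomology $\Ext^i_R(M',M')_j$. Lift $\partial$ to filtered maps $\delta$.

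Suppose that $\delta^2$ raises the filtration by $j\ge1$. Its leading term in $\cE^2_j$ is a cocycle, because $\delta$ commutes with $\delta^2$. By \eqref{van} it equals $\partial\eta+\eta\partial$ for some $\eta\in\cE^1_j$. After subtracting a lift of $\eta$ from $\delta$, the square raises the filtration by $j+1$. This process stops in each homological degree, so we may assume $\delta^2=0$. Then $(\widetilde P_\bullet,\delta)$ resolves a filtered module $\widetilde M'$ with $\gr\widetilde M'=M'$.

Put $\widetilde M=A\oplus\widetilde M'$, and add the summands $R$ and $A$ to the two resolutions. An endomorphism of $M$ of degree $j\ge0$ is induced by a chain map. Lift this chain map to a map $\psi$ of the filtered resolution. The leading term of $\delta\psi-\psi\delta$ is a $1$-cocycle of degree greater than $j$, hence a coboundary by \eqref{van}. Correcting $\psi$ successively, we obtain a chain map with the same leading term. Therefore the natural injection $\gr\End_A(\widetilde M)\to\End_R(M)$ is bijective.

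The Auslander algebra $\End_R(M)$ has global dimension at most $2$. By \eqref{ext}, so has $\End_A(\widetilde M)$. Lemma \ref{aus} gives $\add\widetilde M=\mod A$. Finally, $\End_R(M)$ is generated in degrees $0$ and $1$ and is semisimple in degree $0$. So the filtration of $\End_A(\widetilde M)$ is its radical filtration. Restricting to the summand $A$ gives $A^{\gr}\cong R$.
\end{proof}

For a deformation $A$ of $R$ we lift the primitive idempotents of $R_0$, so that $\gr A(x,y)=R(x,y)$. We have $\rad A=A_{\ge1}$. Also $\soc A=A_{\ge L}$, since $A_{\ge L}$ is annihilated by the radical and both spaces have dimension $\dim R_0$.

\begin{prop}\label{large}
Let $A$ be a filtered deformation of an orbit algebra $R$ of Dynkin type and frequency $f$. If $f>1$, or if $f=1$ and $A$ is split, then $A\cong R$. If $f=1$, then $\ol A\cong\ol R$.
\end{prop}

\begin{proof}
Let $w>L$. By \eqref{cong}, a nonzero space $R(x,y)$ lives in a single degree $j(x,y)\in[0,w-1]$. Assign this degree to $A(x,y)$. Suppose that some map $x\to y\to z$ has nonzero composition. Then $j(x,z)\ge j(x,y)+j(y,z)$ by the filtration. The two sides are congruent modulo $w$ and $j(x,z)<w$, so they are equal. Thus $A$ is graded, and $A\cong\gr A$.

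For $w=L$ the same argument applies to $\ol A$. If $w=L$ and $A=S\oplus\rad A$ for a subalgebra $S$, choose the idempotents in $S$ and give $S$ degree $0$. Then apply the argument to the spaces $(\rad A)(x,y)$, whose degrees lie in $[1,w]$.
\end{proof}

\section{Orbit algebras of fractional frequency.}

In Sections 3--5 products are written in the order of paths. This amounts to passing to opposite algebras, and affects none of the assertions.

A \emph{Brauer tree} $T$ is a finite tree with a cyclic ordering of the edges at each vertex and with a distinguished vertex $E$. The vertices of its quiver $Q_T$ are the edges of $T$. Each vertex $U$ of $T$ gives an oriented cycle of $Q_T$, also called $U$. We omit the loops given by leaves other than $E$. A \emph{switch} is a path of two arrows lying on different cycles. For $x$ on $U$, let $c_{U,x}$ be the path from $x$ going once round $U$, with the exceptions stated below.

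\smallskip
\textbf{Case A.} Here $m\ge2$ is an integer, and $c_{E,x}$ goes $m$ times round $E$. The algebra $A(T,m)$ is given by $Q_T$ and the following relations: all switches, the differences $c_{U,x}-c_{U',x}$, and the paths $c_{U,x}\gamma$ with $\gamma$ an arrow.

\smallskip
\textbf{Case D.} Here $m=3$, the tree has at least two edges, and $E$ is a leaf. So $E$ is a loop $\alpha$ at a vertex $1$. The other cycle $E'$ through $1$ consists of arrows $\beta_j\colon j\to j+1$, with $j$ taken modulo some $q\ge2$. We put $c_{E,1}=\alpha^3$ and $c_{E',j}=\beta_j\cdots\beta_q\alpha\beta_1\cdots\beta_{j-1}$ for $2\le j\le q$, and do not use $c_{E',1}$. For $\lambda\in\{0,1\}$, the algebra $D(T,\lambda)$ has the following relations: the switches at vertices other than $1$, the differences $c_{U,x}-c_{U',x}$ for $x\ne1$, the paths $c_{U,x}\gamma$, and
\[
\beta_q\beta_1,\qquad \alpha^2-\beta_1\cdots\beta_q-\lambda\alpha^3 .
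\]
The algebras $D(T,0)$ and $D(T,1)$ have the same dimension. In characteristic $2$, $D(T,1)$ is Riedtmann's nonstandard algebra (\cite{Rd3}, \cite[Section 3]{S}). Its customary presentation differs from ours by the substitution of $\beta_1-\alpha\beta_1$ for $\beta_1$.

\smallskip
We need the following part of Riedtmann's classification (\cite{BLR}, \cite{Rd2}, \cite{Rd3}; see \cite[Theorem 3.10]{S}).

\begin{thm}\label{ried}
Let $\Lambda'/(g')$ be an orbit algebra of Dynkin type over an algebraically closed field, whose frequency is not an integer. Then $\Lambda'$ is the universal cover, given by the lifted quiver and relations, of an algebra $C=A(T,m)$ or $C=D(T,0)$. The type is $\mathbb A_n$ or $\mathbb D_{3k}$, respectively. The covering group has a generator $\rho$ such that, on objects, $\rho^m=\nu$ and $g'=\rho^s$ for some $s\ge1$.
\end{thm}

The algebra $C$ inherits the height grading, and the paths $c_{U,x}$ span its socle. Put $u=L/m=|\rho|$. Then the cycle $E$ has degree $u$, the cycle $E'$ in case D has degree $2u$, and all other cycles have degree $L$. The frequency is $s/m$, and $w=su$.

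\begin{lem}\label{comb}
The graded algebra $C$ has the following properties.
\begin{enumerate}[\rm(a)]
\item An arrow $x\to y$ has smaller degree than any other nontrivial path from $x$ to $y$.
\item If a switch from $x$ to $y$ of degree $j$ is a relation, then $C(x,y)_{\ge j}=0$.
\item Let $y$ be a vertex not on $E$. Then $C(y,y)$ lives in degrees $0$ and $L$. For $x\ne y$, the spaces $C(x,y)$ and $C(y,x)$ have dimension at most one, except that in case D, for $2\le j\le q$, the spaces $C(1,j)$ and $C(j,1)$ have the bases
\[
\{\beta_1\cdots\beta_{j-1},\ \alpha\beta_1\cdots\beta_{j-1}\}\quad\text{and}\quad\{\beta_j\cdots\beta_q,\ \beta_j\cdots\beta_q\alpha\}.
\]
\item In case D, let $b=\deg\beta_q\beta_1$. Then $C(q,2)_{\ge b}$ is spanned by the nonzero path $\beta_q\alpha\beta_1$, of degree $b+u$.
\end{enumerate}
\end{lem}

\begin{proof}
The cycles of $Q_T$ are arranged as a tree. So an arrow $x\to y$ which is not a loop occurs in every path from $x$ to $y$. The only possible loop is $E$, and every other cycle has degree at least $2u$. This proves (a).

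The algebra $C$ is spanned by the subpaths of the $c_{U,x}$, which gives (c) and (d). It also shows that $C(x,y)=0$ unless $x$ and $y$ lie on a common cycle. In (b), if neither arrow is a loop, then $x$ and $y$ lie on no common cycle. Otherwise we are in case A, and $C(x,y)$ is spanned by the arrow which is not a loop.
\end{proof}

\begin{prop}\label{transfer}
Let $R=\Lambda/(g)$ be an orbit algebra of Dynkin type over $K$, whose frequency is not an integer. Then there are $C$ and $s$ as in Theorem \ref{ried}, with the same type and frequency, such that the following statements hold.
\begin{enumerate}[\rm(i)]
\item The quiver $Q$ of $R$ is the $s$-fold cover of $Q_T$ defined by $\rho^s$. Each arrow $\gamma$ corresponds to a homogeneous $R_0$-bimodule $R_\gamma\subseteq R$, one-dimensional on both sides, of the same degree as in $C$.
\item The nonzero spaces $R(x,y)_j$ are one-dimensional on both sides. The product of the $R_\gamma$ along a path is nonzero exactly when the image of the path is nonzero in $C$.
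\item Let $\Theta$ be the tensor algebra of $\bigoplus R_\gamma$ over $R_0$. The kernel of $\Theta\to R$ is generated by its homogeneous elements of degree at least $L$, by the tensor products along the lifts of those switches which are relations of $C$, and, in case D, by
\begin{enumerate}[\rm(D1)]
\item the tensor products along the lifts of $\beta_q\beta_1$;
\item the elements $t-\chi(t)$, where $\chi$ is a bimodule isomorphism from the tensor product along a lift of $\alpha^2$ to that along the parallel lift of $\beta_1\cdots\beta_q$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Delta$ have $n$ vertices. Suppose first that $\Delta$ is not simply laced. Then every automorphism of the valued quiver $\Z\Delta$ is a power of $\tau$, so $g$ acts as $\tau^{-r}$ for some $r$. The set of the modules $\rad P_x$ is invariant under $\tau^c$, where $c=\gcd(r,h-1)$. It consists of $n$ orbits under $\tau^{h-1}$, by Proposition \ref{heights}. The group $(\tau^c)/(\tau^{h-1})$ permutes these orbits freely, so $(h-1)/c$ divides $n$. But $(n,h-1)$ is one of the coprime pairs $(n,2n-1)$, $(4,11)$, $(2,5)$. So $c=h-1$ and the frequency is an integer, a contradiction.

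Thus $\Delta$ is a simply laced tree, and the algebra $H$ in the proof of Proposition \ref{heights} is $F\otimes_KK\Delta$ for a division algebra $F$. Its indecomposable modules are induced from $K\Delta$. Hence $B\cong F\otimes_KB_0$, with $B_0$ tilted from $K\Delta$. Since $F$ is a symmetric algebra, $\Lambda\cong F\otimes_K\Lambda_0$, where $\Lambda_0=\widehat{B_0}$. Let $K'$ be an algebraic closure of $K$, and put $\Lambda'=K'\otimes_K\Lambda_0$.

Every indecomposable $\Lambda_0$-module $X$ has $\End(X)=K$, since this holds in $D^b(\mod K\Delta)$. So the functors $F\otimes_K-$ and $K'\otimes_K-$ preserve indecomposability. They preserve radicals of projectives and commute with $\tau$. They also preserve almost split sequences, because $\Ext^1(X,\tau X)$ is one-dimensional for nonprojective $X$. By connectedness they identify $\Gamma_\Lambda$, $\Gamma_{\Lambda_0}$ and $\Gamma_{\Lambda'}$.

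The indecomposable $\Lambda'$-modules form the mesh category of this simply connected translation quiver \cite{BG}. Hence the action of $g$ on $\Gamma_\Lambda$ induces an automorphism $g'$ of $\Lambda'$, and Theorem \ref{ried} applies.

The morphism spaces of $\Lambda'$ have dimension at most one, so its arrows are unique up to scalars. It follows that $\Lambda_0$ has the same quiver and the same nonzero paths as $\Lambda'$. In case D, the parallel lifts of $\alpha^2$ and $\beta_1\cdots\beta_q$ are proportional in $\Lambda_0$. The resulting relations, the zero relations listed in (iii), and the relations of degree at least $L$ generate the defining ideal of $\Lambda_0$, because they do so over $K'$. Tensoring with $F$ and passing to $g$-orbits gives (i)--(iii).
\end{proof}

\section{Deformations of frequency smaller than one.}

In this section $R$ is as in Proposition \ref{transfer}, with $s<m$, and $A$ is a filtered deformation of $R$. Let $e$ be the sum of the idempotents at the vertices over $E$, and let $e'=1-e$. We put $\kappa=1$ in case A and $\kappa=2$ in case D.

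The algebra $N_0=eRe$ is generated over its degree zero part by the arrows over $E$, which form one oriented cycle. It is a selfinjective Nakayama algebra, of Loewy length $4$ in case D. Let $N$ be any filtered deformation of $N_0$. The paths from $x$ to $y$ on the cycle are ordered in the same way by length and by degree. Hence $(\rad^iN)(x,y)$ is a term of the filtration, and $\gr(\rad^iN)=\rad^iN_0$. So $N$ is a selfinjective Nakayama algebra too. We put
\[
\fc(N)=\soc N\ \text{ in case A},\qquad \fc(N)=\rad^2N\ \text{ in case D}.
\]
This is a bimodule over $N/\rad^\kappa N$.

\begin{lem}\label{corner}
Let $N=eAe$. Then $\rad^\kappa N$ annihilates $eAe'$ and $e'Ae$, and $eAe'Ae\subseteq\fc(N)$.
\end{lem}

\begin{proof}
In case A, a vertex $y$ of $Q_T$ outside $E$ shares a cycle with at most one vertex $x$ on $E$. The spaces $C(x,y)$ and $C(y,x)$ then live in single degrees, whose sum is $L$. In case D we have $\rad^2N=N_{\ge2u}$. The two degrees of $C(1,j)$ differ by $u$, as do those of $C(j,1)$, and the two lower degrees add up to $2u$. In both cases the claims follow from the filtration.
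\end{proof}

Thus $\rad^\kappa(eAe)+\soc A$ is an ideal of $A$. Let $A^\flat$ be the quotient by this ideal. It is a filtered deformation of the corresponding quotient $R^\flat$ of $R$.

Let $A'$ be one of $A$, $\ol A$, $A^\flat$. A \emph{frame} of $A'$ consists of a subalgebra $S=\prod S_x$ which maps isomorphically onto $R_0$ and, for each arrow $\gamma\colon x\to y$, an $S$-subbimodule $V_\gamma\subseteq A'(x,y)_{\ge\deg\gamma}$ which maps isomorphically onto the image of $R_\gamma$ in $\gr A'$. In case D with $s=1$ we also require
\begin{equation}\label{zero}
V_{\beta_q}V_{\beta_1}=0\quad\text{in }A.
\end{equation}
This makes sense because $A(q,1)$ and $A(1,2)$ are unchanged on passing to $A'$.

\begin{lem}\label{frame}
The algebra $A^\flat$ has a frame. If $A$ or $\ol A$ is split, then it has a frame.
\end{lem}

\begin{proof}
Let $A'=S\oplus V\oplus J^2$ be a split algebra among $A$, $\ol A$, and choose the idempotents in $S$. The radical $J$ is spanned by products of lifts of elements of the $R_\gamma$ along nontrivial paths. For an arrow $\gamma\colon x\to y$, Lemma \ref{comb}(a) therefore gives
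\[
J(x,y)=A'(x,y)_{\ge\deg\gamma},\qquad J^2(x,y)=A'(x,y)_{>\deg\gamma}.
\]
So we can take $V_\gamma=V(x,y)$, apart from \eqref{zero}.

Now let $A'=A^\flat$. In case A, and in case D with $s=2$, each $R^\flat(x,y)$ lives in at most one degree, by Lemma \ref{comb}(c) and \eqref{cong}. Take $S_x=A^\flat(x,x)$ and $V_\gamma=A^\flat(x,y)$, except that $V_\gamma=0$ for the arrows over $E$ in case A.

In case D with $s=1$, make the same choice for the vertices $x\ne1$ and the arrows other than $\alpha,\beta_1,\beta_q$. Put $N=eAe$. By Lemmas \ref{comb}(c) and \ref{corner}, $A(1,2)$ is a free left module of rank one over $N/\rad^2N$. Let $v$ be a generator. The rule $va=\varsigma(a)v$ defines an algebra homomorphism $\varsigma\colon S_2\to N/\rad^2N$. It is bijective modulo the radical, because $R_{\beta_1}$ is one-dimensional on both sides. Put
\[
S_1=\varsigma(S_2),\qquad V_{\beta_1}=vS_2=S_1v,\qquad V_\alpha=\rad N/\rad^2N.
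\]

It remains, for each of the three algebras in case D with $s=1$, to choose $V_{\beta_q}$. Let $v$ generate $V_{\beta_1}$. By Lemma \ref{comb}(c),(d), right multiplication by $v$ maps the two-dimensional left $S_q$-space $A(q,1)$ to the one-dimensional space $A(q,2)_{\ge b}$. It is nonzero on the line $A(q,1)_{>\deg\beta_q}$. Its kernel is the left annihilator of $V_{\beta_1}$ in $A(q,1)$. So the kernel is an $S$-subbimodule complementing this line, and we take it as $V_{\beta_q}$.
\end{proof}

\begin{prop}\label{rigid}
Let $A'$ be one of $A$, $\ol A$, $A^\flat$, and assume that it has a frame. Then there is a filtered isomorphism $\gr A'\to A'$ inducing the identity on the associated graded algebras, except possibly when $A'=A$, we are in case D with $s=1$, and $K$ has characteristic $2$. In that situation, $A\cong R$ or $A\cong F\otimes_KD(T,1)$ for a division algebra $F$.
\end{prop}

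\begin{proof}
The frame defines a filtered homomorphism $\theta\colon\Theta\to A'$. It induces the canonical surjection $\Theta\to\gr A'$, and hence is surjective. It suffices to show that $\theta$ kills the generating relations of $\gr A'$. The extra relations of $\ol R$ and $R^\flat$ are killed by the definitions of $\ol A$ and $A^\flat$.

A homogeneous relation of degree $j$ from $x$ to $y$ is sent into $A'(x,y)_{>j}$. This space vanishes for $j\ge L$, and also for switches, by Lemma \ref{comb}(b). This settles case A.

In case D, the only degree above that of (D1) which can occur is $b+u$. The only degree above that of (D2) is $3u=L$. If $s=2$, both are excluded by \eqref{cong}. If $s=1$, then (D1) holds by \eqref{zero}, and (D2) holds modulo the socle. So we may assume that $s=1$ and $A'=A$.

Put $W=V_{\beta_1}\cdots V_{\beta_q}$. This is a one-dimensional bimodule which maps isomorphically onto $R(1,1)_{2u}$. Hence (D2) holds if and only if $V_\alpha^2=W$. Suppose that it fails. Then $t\mapsto\theta(t-\chi(t))$ gives a bimodule isomorphism from $V_\alpha^{\otimes2}$ to $A(1,1)_{\ge L}\cong V_\alpha^{\otimes3}$. Since $V_\alpha$ is invertible, it is isomorphic to $F=S_1$ as a bimodule. So $V_\alpha$ has a generator $a$ commuting with $F$, and
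\[
W=F(a^2-ca^3)
\]
for a nonzero central element $c$ of $F$.

If the characteristic is not $2$, replace $V_\alpha$ by $F(a-\frac c2a^2)$. We still have a frame, and $(a-\frac c2a^2)^2=a^2-ca^3$. So all relations now hold.

In characteristic $2$, replace $a$ by $ca$, so that $c=1$. We choose generators of the remaining $V_\gamma$ cycle by cycle, starting with $E'$ and moving outwards in $T$. On $E'$ we require their product from the vertex $1$ to be $a^2-a^3$. On a cycle $U$ attached at $x$ to a cycle $U'$ already treated, we require their product from $x$ to be the value of $c_{U',x}$.

On each cycle, all generators but the last are arbitrary, and we use them to identify the new division algebras $S_y$ with $F$. The last generator is then uniquely determined. It commutes with $F$, because the prescribed product does. The chosen elements satisfy the relations of $D(T,1)$ and give a surjection $F\otimes_KD(T,1)\to A$. The two algebras have equal dimension.
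\end{proof}

We now describe the algebras which need not be split. In case A the construction attaches the branches of a Brauer tree to a Nakayama algebra, in the spirit of \cite{GR}.

A \emph{core} of $R$ is a filtered deformation $N$ of $N_0$, together with an algebra isomorphism $\pi$ and an isomorphism $\omega$ of bimodules relative to $\pi$,
\[
\pi\colon N/\rad^\kappa N\to N_0/\rad^\kappa N_0,\qquad \omega\colon\fc(N_0)\to\fc(N),
\]
both filtered and inducing the identity on the associated graded spaces.

In case A, and in case D with $s=2$, every filtered deformation of $N_0$ is a core in a canonical way. Indeed, each $(x,y)$-component of the spaces involved then lives in a single degree. For a core $N$ we put
\[
R[N]=\begin{bmatrix}N&eRe'\\ e'Re&e'Re'\end{bmatrix}.
\]
Here $N$ acts on $eRe'$ and $e'Re$ through $\pi$. The product $eRe'\times e'Re\to N$ is the product of $R$ followed by $\omega$. The other products are those of $N$ and $R$.

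Lemma \ref{corner}, applied to $R$, shows that these rules make sense. They are associative, because $\omega$ is a bimodule map and $\fc(N)\subseteq\rad^\kappa N$ acts as zero on $eRe'$ and $e'Re$. By construction, $R[N]$ is a filtered deformation of $R$.

\begin{prop}\label{core}
The algebra $N=eAe$ has a structure of a core of $R$ such that $A$ is socle equivalent to $R[N]$.
\end{prop}

\begin{proof}
Lemma \ref{frame} and Proposition \ref{rigid} give an isomorphism $A^\flat\cong R^\flat$ which preserves the idempotents and induces the identity on the associated graded algebras. Let $\pi$ be its restriction to $eA^\flat e=N/\rad^\kappa N$.

The map $\omega$ is canonical, except in case D with $s=1$. In that case, form the product $W=V_{\beta_1}\cdots V_{\beta_q}$ in $A$. It is a one-dimensional $S_1$-subbimodule of $\rad^2N$ which maps isomorphically onto $(N_0)_{2u}$. Define $\omega$ to be the inverse map in degree $2u$, and the canonical map in degree $3u$. It respects the action of $S_1$. It also respects the action of $\rad N/\rad^2N$, which takes values in the socle and so is determined by $N_0$.

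The three corners of $\ol A$ other than $e\ol Ae=N/\soc N$ agree with those of $A^\flat$. So we obtain a linear bijection from $\ol A$ to $\ol{R[N]}$. It respects all products, except possibly $eAe'\times e'Ae\to N/\soc N$. By Lemma \ref{corner}, this product takes values in $\fc(N)/\soc N$. That space is zero in case A. In case D it lives in the single degree $2u$, which is the smallest possible sum of the degrees of the two factors. Hence in both algebras this product is the one induced by $R$.
\end{proof}

\section{Algebras over imperfect fields.}

In this section $K$ has characteristic $p>0$, $a\in K\setminus K^p$, and $F=K(\zeta)$ with $\zeta^p=a$. The examples rest on the classical fact that $K[X]/((X^p-a)^k)$, for $k\ge2$, has no coefficient field containing $K$.

\begin{prop}\label{counter}
Let $C$ be $A(T,m)$ or $D(T,0)$, and let $1\le s<m$. There is a selfinjective $K$-algebra $A$ of finite representation type, with the type of $C$ and frequency $s/m$, such that $\ol A$ is not split.
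\end{prop}

\begin{proof}
Let $R$ be the $s$-fold cover of $C$, taken over the field $F$. It is an orbit algebra over $F$ of the required type and frequency (see \cite[Section 5]{JPS}). Let $z$ be the sum of the closed paths going once round the cycle over $E$; in case D with $s=1$, take $z=\alpha^2$ instead.

The element $z$ is homogeneous of degree less than $L$. It commutes with the arrows over $E$, and is annihilated on both sides by all other arrows. So it is central, and $F[z]\cong F[t]/(t^k)$ for some $k\ge2$.

By Cohen's structure theorem, there is a ring isomorphism $K[X]/((X^p-a)^k)\to F[z]$ which is the identity on the residue field and sends $X^p-a$ to $z$. Let $\iota\colon K\to F[z]$ be its restriction to $K$, and let $\xi$ be the image of $X$. Define $A$ to be the ring $R$, made into a $K$-algebra by $\iota$. It is finite dimensional and selfinjective, and it has the same Auslander--Reiten quiver as $R$.

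Suppose that $\ol A=S\oplus V\oplus J^2$ is split. Then $S\cong F\times\dots\times F$ as a $K$-algebra. Let $\eta\in S$ correspond to $(\zeta,\dots,\zeta)$, so that $\eta^p=\iota(a)$ and $\xi-\eta\in J$. As $\xi$ is central, $\eta v-v\eta\in V\cap J^2=0$ for all $v\in V$. Since $S$ and $V$ generate $\ol A$, the element $\eta$ is central. Thus $y=\xi-\eta$ is a central element of $J$ with $y^p=z$.

Let $y_x$ denote the component of $y$ in $\ol R(x,x)$, and let $x$ lie over $E$. We claim that $y_x$ has no terms of degree less than $\deg z$. This follows from \eqref{cong}, except in case D with $s=1$. There $y_2=0$ by Lemma \ref{comb}(c), so $y_1\beta_1=\beta_1y_2=0$. Since $\alpha\beta_1\ne0$ in $\ol R$, the coefficient of $\alpha$ in $y_1$ is zero. This proves the claim.

Hence $y_x^p$ has only terms of degree at least $p\deg z$. This contradicts $y^p=z$.
\end{proof}

The smallest of these algebras is $K[X]/((X^p-a)^3)$. The algebra $K[X]/((X^p-a)^2)$ has frequency $1$ and is not split, so socle equivalence cannot be replaced by isomorphism in Theorem B(1).

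The algebras of Proposition \ref{counter} are orbit algebras as abstract rings. The following one is not, even up to socle equivalence.

\begin{exa}
The derivation $\partial=t^2\frac{d}{dt}$ of $K[t]/(t^4)$ satisfies $\partial^p=0$. So $X^p$ is central in the Ore extension $(K[t]/(t^4))[X;\partial]$. Let $A$ be the quotient by $X^p-a$. Then $A$ has the basis $X^it^j$, with $i<p$ and $j<4$, and $Xt-tX=t^2$.

We have $tA=At$ and $A/tA=F$. Hence $A$ is a local selfinjective Nakayama algebra of length $4$. The ring $\ol A=A/t^3A$ is not commutative, while its radical graded ring $F[t]/(t^3)$ is. A split local uniserial algebra is isomorphic to its radical graded algebra. By Lemma \ref{split}, the ring $\ol A$ is therefore not isomorphic to $\ol R$ for any orbit algebra $R$ of Dynkin type over any field.
\end{exa}

\section{Proofs of the main results.}

\begin{proof}[Proof of Theorem A]
The powers of the radical of $\mod A$ filter $A=\End_A(A)$, with associated graded algebra $A^{\gr}$. So (i) implies (ii) by Proposition \ref{direct}. The converse and the uniqueness of $R$ are Proposition \ref{converse}. The equality of the Auslander--Reiten quivers is part of Proposition \ref{direct}.
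\end{proof}

\begin{proof}[Proof of Theorem B]
Part (1) is contained in Proposition \ref{large}. Part (2) follows from Propositions \ref{transfer} and \ref{core}, and from Theorem A applied to $R[N]$. In (3), the condition is necessary by Lemma \ref{split}. Its sufficiency, and part (4), follow from Proposition \ref{large} if $f\ge1$, and from Lemma \ref{frame} and Proposition \ref{rigid} if $f<1$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $K$ be perfect. By Wedderburn's principal theorem, the radical $J$ of any $K$-algebra has a separable complementary subalgebra $S$. As $S\otimes_KS^{\mathrm{op}}$ is semisimple, the bimodule $J^2$ has a complement in $J$. So every algebra is split, and Theorem B(3) gives (i).

Let $K$ be imperfect. By Proposition \ref{transfer}, every type and frequency $f<1$ of an orbit algebra comes from a pair $C,s$ with $s<m$. Now apply Proposition \ref{counter} and Theorem B(3).
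\end{proof}

\begin{proof}[Proof of Corollary D]
Write $A^{\gr}=\Lambda/(g)$, so that $f=w/L$ with $w=|g|$. Clearly (i) implies (ii).

(iv)$\Rightarrow$(i). Each map in a cycle of length $k$ has a nonzero class in some $\cG_j$, and $1\le j\le L$ by Proposition \ref{heights}(i). The sum of these degrees is a positive multiple of $w$. Hence $w\le kL$, and so $k\ge f>r$.

(ii)$\Rightarrow$(iv). It suffices to find a cycle of projective modules of length $\lceil f\rceil$. If $f$ is an integer, then $g\nu^{-f}$ fixes an object $x$, by Proposition \ref{heights}(iv). This gives nonzero maps $x\to\nu x\to\dots\to\nu^fx=gx$. Otherwise $f=s/m$ as in Proposition \ref{transfer}. For $x$ over $E$ we have $\Lambda(x,\rho^ix)\ne0$ for $1\le i\le m$. So we can pass from $x$ to $gx=\rho^sx$ in $\lceil s/m\rceil$ such steps. In both cases the maps lift to nonzero radical maps between projective $A$-modules.

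(iv)$\Rightarrow$(iii). We have $f>1$, so $A\cong\Lambda/(g)$ by Theorem B(1). Write $\Lambda=\wB$ as in Proposition \ref{heights}(ii). The layers $\nu^iB$ are then consecutive intervals of heights. The automorphism $\varphi=g\nu^{-r}$ has $|\varphi|>0$, so it is positive. It cannot map a finite layer into itself, so it is strictly positive.

(iii)$\Rightarrow$(iv). Let $\varphi$ be strictly positive. If $|\varphi|<0$, its iterates would move an object into arbitrarily low layers, contradicting positivity. If $|\varphi|=0$, all its orbits would be finite, so by positivity it would preserve every layer. Hence $|\varphi|>0$, and $f=r+|\varphi|/L>r$.
\end{proof}

\end{document}
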